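\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\runin}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\eb}[1]{\emph{\textbf{#1}}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ob}{\overline{\omega}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Finiteness results for lattice triangles]{Hodge-Teichm\"uller planes and finiteness results for lattice triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all but finitely many lattice triangles belong to the four known infinite families. For triangles whose angles have odd common denominator we obtain a complete classification.

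The unfolding of a lattice triangle carries explicit Hodge-Teichm\"uller planes. We expand the condition defining these planes in a power series along the Teichm\"uller disk, and evaluate terms of order up to three by residues.
\end{abstract}

\maketitle

\section{Introduction}

\runin{Context.} A triangle with angles in $\pi\bQ$ unfolds to a translation surface. It is a \emph{lattice triangle} if the Veech group of this surface is a lattice, so that the surface generates a Teichm\"uller curve. Veech showed that billiards in such a triangle are, in each direction, either periodic or uniquely ergodic \cite{V}.

Four infinite families of lattice triangles are known \cite{V, Vo, Wa}. Their angles, divided by $\pi$, are
\begin{equation}\label{E:families}
\begin{gathered}
\left(\tfrac1k,\tfrac{k-2}{2k},\tfrac12\right),\qquad
\left(\tfrac1k,\tfrac{k-1}{2k},\tfrac{k-1}{2k}\right),\\
\left(\tfrac1k,\tfrac1k,\tfrac{k-2}{k}\right),\qquad
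\left(\tfrac1{2k},\tfrac1k,\tfrac{2k-3}{2k}\right).
\end{gathered}
\end{equation}
Four further examples are known. Three are acute, with angles proportional to $(3,4,5)$, $(2,3,4)$ and $(3,5,7)$. The fourth is Hooper's obtuse triangle $(1,4,7)$ \cite{H}. This list is conjectured to be complete.

Kenyon-Smillie and Puchta settled the acute and right cases \cite{KS,P}. Larsen-Norton-Zykoski settled the case of an angle at least $3\pi/4$, and reduced the case of an angle greater than $2\pi/3$ to six infinite families \cite{LNZ}. For obtuse angles up to $2\pi/3$, the best result we know is that the lattice triangles have density zero \cite{A}. Both of these papers rely on a criterion of Mirzakhani and Wright \cite{MiW}, and infinitely many triangles not on the list pass this criterion. The finiteness theorems for Teichm\"uller curves in \cite{MaW, EFW} do not apply, because the genus of the unfolding is unbounded.

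\runin{Statement of results.} We write the angles of a rational triangle as $\pi\alpha,\pi\beta,\pi\gamma$, where
$$(\alpha,\beta,\gamma)=\left(\frac pn,\frac qn,\frac rn\right),\qquad n=p+q+r,\qquad \gcd(p,q,r)=1,$$
and call $n$ the \emph{denominator}. Let $J(n)=2^{\nu}$, where $\nu$ is the number of distinct primes dividing $n$.

\begin{thm}\label{T:main}
Only finitely many lattice triangles lie outside the families \eqref{E:families}. Any that is not one of the three acute examples is obtuse, and its denominator $n$ is even and satisfies $n<(2000\,J(n))^4$.
\end{thm}

\begin{thm}\label{T:odd}
An obtuse lattice triangle with odd denominator $n$ has angles $\pi/n$, $\pi/n$, $(n-2)\pi/n$.
\end{thm}

We do not prove the full conjecture: the finitely many even denominators allowed by Theorem \ref{T:main} remain to be checked.

The proofs use the \emph{Hodge-Teichm\"uller planes} of Matheus and Wright \cite{MaW}. These are the planes in cohomology that stay compatible with the Hodge decomposition over a whole Teichm\"uller disk. On the unfolding of a lattice triangle, each unit of $\bZ/n$ determines such a plane. The Mirzakhani-Wright criterion tests the first derivative of the compatibility condition. We test the second and third derivatives as well, together with a version for relative periods.

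For an obtuse triangle we always take $\gamma>1/2$, and we put $\delta=2\gamma-1$, so that $2\alpha+2\beta+\delta=1$. For $a\in\bZ/n$, let $x_1,x_2,x_3$ be the fractional parts of $a\alpha,a\beta,a\gamma$.

\begin{thm}\label{T:obstruct}
Every obtuse lattice triangle has the following properties.
\begin{enumerate}
\item[(A)] If $a$ is a unit and $2a\ne 2$, then at most one of the inequalities $x_1<2\alpha$, $x_2<2\beta$, $x_3<\delta$ holds.
\item[(B)] If $a$ is a unit with $x_1+x_2+x_3=1$ and $x_3=\delta$, then $a=2$, and both $p$ and $q$ divide $n$.
\item[(C)] If $4\mid n$ and $r$ is odd, then the one of $\alpha,\beta$ with even numerator is at most $1/3$, and the one with odd numerator is at most $1/6$.
\item[(D)] If $n$ is odd, then $\alpha,\beta<1/4$.
\end{enumerate}
\end{thm}

Here the numerators are $p$ and $q$. Property (A) is the criterion of \cite{MiW}, in the form given in \cite{LNZ}. To our knowledge the other three are new. Hooper's triangle attains the bound $1/3$ in (C).

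Theorem \ref{T:odd} follows quickly from Theorem \ref{T:obstruct}. For even denominators we prove two more statements.

\begin{thm}\label{T:even}
Suppose that $n$ is even, $n\geq (2000\,J(n))^4$, $\alpha\le\beta$ and $1/2<\gamma<3/4$. If (A), (B) and (C) hold, then $(p,q,r)=(1,q,3q+1)$.
\end{thm}

\begin{thm}\label{T:last}
For $q\geq 3$, the triangle $(1,q,3q+1)$ is not a lattice triangle.
\end{thm}

We also use the two classification results mentioned above.

\begin{thm}[Kenyon-Smillie \cite{KS}, Puchta \cite{P}]\label{T:KS}
An acute or right lattice triangle belongs to one of the first two families in \eqref{E:families}, or is one of the three acute examples.
\end{thm}

\begin{thm}[Larsen-Norton-Zykoski \cite{LNZ}]\label{T:LNZ}
A lattice triangle with an angle of at least $3\pi/4$ belongs to one of the last two families in \eqref{E:families}.
\end{thm}

\begin{proof}[\eb{Proof of Theorem \ref{T:main} using Theorems \ref{T:odd}--\ref{T:LNZ}.}]
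Take a lattice triangle that is neither in \eqref{E:families} nor one of the three acute examples. Theorems \ref{T:KS} and \ref{T:LNZ} give $1/2<\gamma<3/4$, and Theorem \ref{T:odd} shows that $n$ is even. If $n\ge(2000\,J(n))^4$, then Theorems \ref{T:obstruct} and \ref{T:even} show that the triangle is $(1,q,3q+1)$ with $q\geq3$, against Theorem \ref{T:last}. Since $J(n)=n^{o(1)}$, only finitely many $n$ satisfy the opposite inequality.
\end{proof}

\runin{More on the proofs.} The Taylor coefficients of the period matrix along a Teichm\"uller disk are integrals of iterated Beurling transforms. On the unfolding of a triangle these iterates are polynomials in one explicit non-holomorphic function, and Stokes' Theorem turns each integral into a single residue.

A difficulty with (A) alone is that $\bZ/n$ may have no small units other than $\pm1$. The other three properties use units that are always available: $2$ when $n$ is odd, and $1+n/2$ when $4\mid n$. For Theorem \ref{T:even} we read (A) as saying that a certain rectangle contains almost no lattice points labelled by units, and we apply Minkowski's Theorem. Theorem \ref{T:last} is proved by finding two parallel cylinders with incommensurable moduli.

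\runin{References.} The existence of the planes we use, and the constraint on their relative periods, are theorems of M\"oller \cite{M1,M2}. The latter constraint has been used in classification problems since McMullen's work in genus two \cite{Mc}. Matheus and Wright suggest studying the second derivative of the period matrix in the last section of \cite{MaW}. The first derivative is given by the Ahlfors-Rauch formula, which Forni brought to this subject \cite{Fo}.

Bounds on gaps between units were applied to triangles in \cite{P, LNZ}. Integrals of polynomials in a non-holomorphic function are reduced to residues in a different setting in \cite{LZ}. For another recent classification valid in all genera, see Lee's work on algebraically primitive Teichm\"uller curves in hyperelliptic components \cite{Le}.

\runin{Organization.} Section \ref{S:defs} describes the unfolding and recalls M\"oller's theorems. Section \ref{S:taylor} derives the Taylor expansion, and Section \ref{S:res} uses it to prove Theorem \ref{T:obstruct}. Theorems \ref{T:odd}, \ref{T:even} and \ref{T:last} are proved in Sections \ref{S:odd}, \ref{S:even} and \ref{S:cyl}. Section \ref{S:open} lists open problems.

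\section{Definitions}\label{S:defs}

\subsection{Hodge-Teichm\"uller planes.} Let $(X,\omega)$ be a translation surface. For $|t|<1$, let $X_t$ be the same topological surface with the complex structure in which $\omega+t\ob$ is holomorphic. The $X_t$ form the Teichm\"uller disk of $(X,\omega)$.

A plane $P\subset H^1(X,\bR)$ is \emph{Hodge-Teichm\"uller} if, for every $t$, the space $P\otimes\bC$ contains the class of a nonzero holomorphic form on $X_t$. One example is the \emph{tautological plane}, spanned by the real and imaginary parts of $\omega$. Its \emph{Galois conjugates} are its images under $\operatorname{Aut}(\bC)$, which acts on $H^1(X,\bQ)\otimes\bC$.

\begin{thm}[M\"oller \cite{M1,M2}; see also \cite{Fi}]\label{T:moller}
Suppose that $(X,\omega)$ generates a Teichm\"uller curve.
\begin{enumerate}
\item Each Galois conjugate of the tautological plane is a Hodge-Teichm\"uller plane.
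\item If $c$ is a path joining two zeros of $\omega$, there is $c_0\in H_1(X,\bQ)$ with the following property. For every $t$, and every holomorphic form $\eta$ on $X_t$ whose class lies in the complex span of these planes, $\int_c\eta=\int_{c_0}\eta$.
\end{enumerate}
\end{thm}

The second statement says that the difference of two zeros is torsion in the factor of the Jacobian defined by these planes. The functional given by $c_0$ on their span is rational and depends continuously on $t$, which is why it is independent of $t$.

\subsection{The unfolding.} By the Schwarz-Christoffel formula, the unfolding of the triangle is, up to scale and rotation, the smooth model $X$ of the curve
$$y^n=z^p(z-1)^q,\qquad\text{with}\qquad \omega=\frac{y\,dz}{z(z-1)}.$$
The \emph{vertices} are the points over $z=0,1,\infty$; they come from the angles $\alpha,\beta,\gamma$ respectively. The points over $0$ are zeros of $\omega$ unless $p\mid n$, and likewise for the other two fibers. In particular, for an obtuse triangle the points over $\infty$ are zeros. We do not mark the vertices that are not zeros.

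The deck group is generated by $T(z,y)=(z,\zeta y)$, where $\zeta=e^{2\pi i/n}$. A function or form has \emph{character} $a$ if $T^*$ multiplies it by $\zeta^a$. When $(e_1,e_2)\equiv a(\alpha,\beta)$ modulo $\bZ^2$, we write $z^{e_1}(z-1)^{e_2}$ for the meromorphic function $y^az^{e_1-a\alpha}(z-1)^{e_2-a\beta}$ on $X$.

We recall the standard description of the eigenspace $H_a\subset H^1(X,\bC)$ of character $a$. It has dimension one if $x_1,x_2,x_3$ are all nonzero, and is zero otherwise. We call $a$ \emph{holomorphic} if the $x_j$ are nonzero with sum $1$. In that case $H_a$ is spanned by the holomorphic form
$$\eta_a=f_a\,\omega,\qquad f_a=z^{x_1-\alpha}(z-1)^{x_2-\beta}.$$
If the sum is $2$, then $-a$ is holomorphic.

The complexified tautological plane is $H_1\oplus H_{-1}$. Its Galois conjugates are the planes $H_a\oplus H_{-a}$ with $a$ a unit.

\section{Expanding along the Teichm\"uller disk}\label{S:taylor}

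Let $(X,\omega)$ be any translation surface. For $F\in L^2(X,|\omega|^2)$, the Hodge decomposition gives $F\ob=\overline{\varphi}+\db u$, with $\varphi$ a holomorphic form and $u$ a function. The \emph{Beurling transform} of $F$ is $BF=\partial u/\omega$. Put
$$\langle F,G\rangle=\int_X FG\,\omega\wedge\ob.$$
The operator $B$ is symmetric for this bilinear pairing. Indeed, if $G\ob=\overline\psi+\db v$, then $\langle BF,G\rangle=\int\partial u\wedge\db v$, and this is symmetric in $u$ and $v$ because $\int du\wedge dv=0$.

\begin{prop}\label{P:test}
Consider the unfolding of a lattice triangle, and let $a$ be a holomorphic unit.
\begin{enumerate}
\item If $b\neq a$ is holomorphic, then $\langle B^if_a,B^jf_b\rangle=0$ for all $i,j\geq0$.
\item If $u$ is a Lipschitz function with $\db u=f_a\ob$, then $u$ takes the same value at all zeros of $\omega$.
\end{enumerate}
\end{prop}

Note that $b$ is not required to be a unit.

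\begin{proof}
Write $B^{k-1}f_a\,\ob=\overline{\varphi}_k+\db u_k$, and set
$$\eta(t)=\sum_{k\geq0}t^kB^kf_a\,(\omega+t\ob)=\eta_a+\sum_{k\geq1}t^k\,(du_k+\overline\varphi_k).$$
The operator $F\ob\mapsto\partial u$ is bounded on $L^4$ forms, with respect to a smooth metric on $X$. So for small $t$ the series converges in $L^4$, and, with the $u_k$ normalized to have mean zero, $\sum t^ku_k$ converges uniformly. The first expression shows that $\eta(t)$ has type $(1,0)$ on $X_t$, and the second that it is closed. Hence it is holomorphic on $X_t$.

For small $t$, a holomorphic form on $X_t$ is determined by the component of its class in $H^{1,0}(X)$. By Theorem \ref{T:moller}(1), $X_t$ has a nonzero holomorphic form whose class is in the span of $\eta_a$ and $\overline\eta_a$. This form must be a multiple of $\eta(t)$. Therefore every $\varphi_k$ is a multiple of $\eta_a$, and
$$\langle B^{k-1}f_a,f_b\rangle=\int_X\eta_b\wedge(\overline\varphi_k+\db u_k)=\int_X\eta_b\wedge\overline\varphi_k=0,$$
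since the last integrand has character $b-a\neq0$. The symmetry of $B$ now gives (1).

For (2), take $c$ and $c_0$ as in Theorem \ref{T:moller}(2). The real chain $c-c_0$ annihilates $\eta(t)$ for all small $t$. In particular it annihilates $\eta_a$, and hence also $\overline\varphi_1$. Taking the coefficient of $t$ gives $\int_c du_1=0$. Finally, $u-u_1$ is constant.
\end{proof}

\section{Four residues}\label{S:res}

In this section we prove Theorem \ref{T:obstruct}. The triangle is obtuse throughout, and we do not assume $\alpha\le\beta$. Put
$$\sigma=\alpha+\beta<\tfrac12,\qquad \mu=\alpha/\sigma\in(0,1),\qquad D=z(z-1),\qquad L=\sigma z-\alpha.$$
Near a vertex, $w$ denotes the primitive of $\omega$ that vanishes at the vertex. For a meromorphic function $F$ we write $F'=dF/\omega$.

\subsection{An auxiliary function.} The form $dz/y$ has character $-1$, and its poles lie over $\infty$. Near these poles, $\gamma\,dz/y$ has the primitive $DV/y$, where $V$ is the power series in $1/z$ determined by
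\begin{equation}\label{E:V}
\frac{d}{dz}(DV)=\gamma+LV,\qquad V=\frac1z+\frac{\mu}{z^2}+\cdots.
\end{equation}
So $dz/y$ has no residues, and defines a class in $H_{-1}=\bC\ob$. This class is nonzero, because its cup product with $\omega$ is a nonzero multiple of the residue at $\infty$ of $(DV/y)\,\omega=V\,dz$. Consequently there are a constant $\kappa\neq0$ and a function $h$ of character $-1$ such that
$$dh=\ob-\kappa\gamma\,dz/y.$$

Near each vertex put $W=\overline w-h$. This is a meromorphic primitive of $\kappa\gamma\,dz/y$. The stabilizer of the vertex in the deck group is nontrivial and acts on $W$ by a faithful character, which fixes the constant of integration. Thus
$$W=\kappa DV/y\quad\text{over }\infty,\qquad\qquad W=o(|w|)\quad\text{over }0\text{ and }1.$$
For the second statement, note that over $0$ we have $|W|\asymp|z|^{1-\alpha}$ and $|w|\asymp|z|^\alpha$, with $\alpha<1/2$; the points over $1$ are similar.

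Let $a$ be holomorphic and write $f=f_a$. Let $\chi_1$ be $1$ if $x_1<2\alpha$ and $0$ otherwise, and define $\chi_2$ in the same way from $x_2<2\beta$. The fractional parts of $(a-2)\alpha$ and $(a-2)\beta$ are then $x_1^*=x_1-2\alpha+\chi_1$ and $x_2^*=x_2-2\beta+\chi_2$. Put
$$M=z^{x_1^*}(z-1)^{x_2^*},\qquad \ell=z^{1-\chi_1}(z-1)^{1-\chi_2},$$
so that $fW=\kappa M\ell V$ over $\infty$. Let $P$ be the polynomial part of $\ell V$, and let $m=\kappa MP$.

\begin{lem}\label{L:u}
Suppose that $x_1^*+x_2^*\le1$. Then $u=fh+m$ is Lipschitz and satisfies $\db u=f\ob$. Near each vertex, $u=f\overline w+U$ with $U=m-fW$ holomorphic, and
$$Bf=f'\,\overline w+U'.$$
\end{lem}

\begin{proof}
Away from the vertices $u$ is smooth, and $\db u=f\,\db h=f\ob$. Near a vertex, the function $f\overline w$ is Lipschitz and vanishes at the vertex, because $f\omega$ is holomorphic. It remains to see that $U$ is bounded. Over $0$ and $1$, the function $m$ is bounded and $fW$ tends to zero. Over $\infty$ we have $U=\kappa M(P-\ell V)=O(|z|^{x_1^*+x_2^*-1})$.
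\end{proof}

\subsection{From integrals to residues.} Let $f=f_a$ and $g=f_b$ for holomorphic $a$ and $b$. When Lemma \ref{L:u} applies to $g$, we write $\widetilde U$ for the resulting function $U$. Below, $\Res$ is the sum of the residues at the points over $\infty$.

\begin{lem}\label{L:res}
We have
\begin{align*}
\langle f,g\rangle&=-2\pi i\,\Res\ fgW\omega,\\
\langle Bf,g\rangle&=-2\pi i\,\Res\ \left(\tfrac12f'W^2+U'W\right)g\,\omega,\\
\langle Bf,Bg\rangle&=-2\pi i\,\Res\ \left(\tfrac13f'g'W^3+\tfrac12(f'\widetilde U'+g'U')W^2+U'\widetilde U'W\right)\omega,
\end{align*}
provided that Lemma \ref{L:u} applies to each function on which $B$ acts.
\end{lem}

\begin{proof}
Each integrand has the form $F\,\omega\wedge\ob$, where $F=\sum F_jh^j$ and the $F_j$ are meromorphic with poles only at vertices. Put $G=\sum F_jh^{j+1}/(j+1)$, so that $d(G\omega)=F\,\ob\wedge\omega$. By Stokes' Theorem, the integral is the limit as $\epsilon\to0$ of the sum over the vertices of $\oint_{|w|=\epsilon}G\omega$.

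Near a vertex, write $F=\widehat F(\overline w)$, where $\widehat F$ is a polynomial with meromorphic coefficients, and expand $G$ in powers of $\overline w$ in the same way. On the contour $\overline w=\epsilon^2/w$, so each term of positive degree contributes a constant times a positive power of $\epsilon$. The term of degree zero is the value of $G$ at $h=-W$, which is
$$-\int_0^W\widehat F(\tau)\,d\tau.$$
In the three cases, $\widehat F(\tau)$ is $fg$, $(f'\tau+U')g$ and $(f'\tau+U')(g'\tau+\widetilde U')$. This gives the stated forms.

Over $0$ and $1$, the functions $f,g,U',\widetilde U'$ are $o(|w|^{-1})$, the functions $f',g'$ are $o(|w|^{-2})$, and $W=o(|w|)$. So there the forms are $o(|w|^{-1})\,dw$ and have no residue.
\end{proof}

In each application, the form in Lemma \ref{L:res} will be $\Phi(z)\,dz$ for a Laurent series $\Phi$ at $\infty$. Then $\Res$ is $-n$ times the coefficient of $z^{-1}$ in $\Phi$.

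\subsection{The obstructions.} We now suppose that the triangle is a lattice triangle.

\begin{proof}[\eb{Proof of (A).}]
Let $\chi$ be the number of inequalities that hold. The fractional parts of $(a-2)\alpha$, $(a-2)\beta$, $(a-2)\gamma$ have sum $x_1+x_2+x_3-1+\chi$, and this sum is at most $2$. If $\chi\ge2$, it follows that $a$ and $b=2-a$ are both holomorphic. Also $b\neq a$, and $f_af_b=\ell$ is one of $1$, $z$, $z-1$.

By Lemma \ref{L:res}, $\langle f_a,f_b\rangle$ is a nonzero multiple of the coefficient of $z^{-1}$ in $\ell V$. This coefficient is $1$, $\mu$ or $\mu-1$, contradicting Proposition \ref{P:test}(1).
\end{proof}

\begin{proof}[\eb{Proof of (B).}]
The unit $a$ is holomorphic, and $x_1+x_2=2\alpha+2\beta$.

Suppose that $a\ne2$. Then exactly one of $\chi_1,\chi_2$ is $1$. Thus $x_1^*+x_2^*=1$, $P=1$, and $\ell$ is $z$ or $z-1$. The function $u$ of Lemma \ref{L:u} is nonzero over $\infty$, since there $|M|\sim|z|$ and $\ell V-1$ has leading term $\mu/z$ or $(\mu-1)/z$. As $u$ has character $a-2\neq0$, it cannot be constant on this fiber. This contradicts Proposition \ref{P:test}(2).

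So $a=2$. Now $M=1$, $\ell=D$ and $P=z+\mu-1$. The values of $u$ over $0$, $1$ and $\infty$ are $\kappa(\mu-1)$, $\kappa\mu$ and $0$. These are distinct, so by Proposition \ref{P:test}(2) the points over $0$ and $1$ are not zeros of $\omega$. That is, $p\mid n$ and $q\mid n$.
\end{proof}

\begin{proof}[\eb{Proof of (C).}]
Label the acute angles so that $p$ is even and $q$ is odd. Then $1+n/2$ is a holomorphic unit, with fractional parts $(\alpha,\beta+\frac12,\gamma-\frac12)$. Put $g=f_{1+n/2}=(z-1)^{1/2}$.

Suppose that $\beta>1/6$ or $\alpha>1/3$. For the character $3+n/2$, the pair $(x_1,x_2)$ is $(3\alpha,3\beta-\frac12)$ in the first case and $(3\alpha-1,3\beta+\frac12)$ in the second. In both cases $x_1+x_2=3\sigma-\frac12<1$, so this character is holomorphic. Lemma \ref{L:u} applies to $f=f_{3+n/2}$, with
$$M=z^\alpha(z-1)^{\beta+1/2},\qquad P=1,\qquad m=\kappa M.$$
We have $\ell=z$ in the first case and $\ell=z-1$ in the second.

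Using $U=m-fW$, and discarding exact forms, we rewrite the second form in Lemma \ref{L:res}:
\begin{align*}
\left(\tfrac12f'W^2+U'W\right)g\,\omega&=gW\,dm-\tfrac12g\,d(fW^2)\\
&\equiv\left(\tfrac12fW^2-mW\right)dg-mg\,dW\\
&=\frac{U^2-m^2}{2f}\,dg-mg\,dW.
\end{align*}
Here $mg\,dW$ is a constant times $(z-1)\,dz$, and
$$M^2\,dg/f=\tfrac12z^{\chi_1}(z-1)^{\chi_2}\,dz.$$
So the terms involving $m$ have no residue, and we are left with
$$\tfrac14\kappa^2(\ell V-1)^2\,z^{\chi_1}(z-1)^{\chi_2}\,dz.$$
Since $\chi_1+\chi_2=1$, the coefficient of $z^{-1}$ is $\kappa^2\mu^2/4$ or $\kappa^2(\mu-1)^2/4$. Hence $\langle Bf,g\rangle\neq0$, contradicting Proposition \ref{P:test}(1) for the unit $1+n/2$.
\end{proof}

\begin{proof}[\eb{Proof of (D).}]
Since $n$ is odd, neither angle equals $1/4$. Suppose that $\beta>1/4$, so that $\alpha<1/4$. Then $2$ is a holomorphic unit, and $4$ is holomorphic with $(x_1,x_2)=(4\alpha,4\beta-1)$. Lemma \ref{L:u} applies to both
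$$f=f_2=y\qquad\text{and}\qquad g=f_4=y^3/(z-1).$$
The third form in Lemma \ref{L:res} is homogeneous of degree three in $\kappa$, so we compute with $\kappa=1$. Over $\infty$,
$$W=DV/y,\qquad U=z+\mu-1-DV,\qquad \widetilde U=y^2(1-zV).$$
Put $K=3L-z$ and $N=\gamma z-2L$. From \eqref{E:V} and $dy/y=L\,dz/D$ we get
$$f'=L,\qquad g'=\frac{y^2K}{z-1},\qquad U'=-\frac Dy(LV-\sigma),\qquad \widetilde U'=-y(zKV+N).$$
The form is therefore $\Phi\,dz$, where
\begin{equation}\label{E:Phi}
\Phi=\tfrac13zDLK\,V^3+\tfrac12D(LN-\sigma zK)\,V^2-\sigma DN\,V.
\end{equation}

We expand in $v=z-\mu$. Put $k=3\sigma-1$, $l=\gamma-k+1$, $d_1=2\mu-1$ and $d_0=\mu(1-\mu)$. Then
\begin{gather*}
L=\sigma v,\qquad D=v^2+d_1v-d_0,\qquad N=\gamma\mu-kv,\\
zK=kv^2+(k-1)\mu v-\mu^2,\qquad LN-\sigma zK=\sigma(-2kv^2+l\mu v+\mu^2).
\end{gather*}
By \eqref{E:V}, $V=v^{-1}+c_2v^{-3}+c_3v^{-4}+\cdots$ for some constants $c_2,c_3$. The coefficients of $v^{-1}$ in the three terms of \eqref{E:Phi} are $\sigma$ times
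\begin{align*}
-\tfrac13\left((k-1)\mu d_0+\mu^2d_1\right)&+c_2\left(kd_1+(k-1)\mu\right)+kc_3,\\
\tfrac12\left(\mu^2d_1-l\mu d_0\right)&+c_2\left(l\mu-2kd_1\right)-2kc_3,\\
\gamma\mu d_0&+c_2\left(kd_1-\gamma\mu\right)+kc_3.
\end{align*}
When these are added, $c_2$ and $c_3$ cancel. Since $\gamma-\frac13(k-1)-\frac12l=\frac16$, the total is
$$\tfrac16\sigma\mu(\mu d_1+d_0)=\tfrac16\sigma\mu^3\neq0.$$
Hence $\langle Bf_2,Bf_4\rangle\neq0$, contradicting Proposition \ref{P:test}(1).
\end{proof}

\section{Odd denominators}\label{S:odd}

\begin{proof}[\eb{Proof of Theorem \ref{T:odd} using Theorem \ref{T:obstruct}.}]
The unit $a=2$ has fractional parts $(2\alpha,2\beta,\delta)$. By (B), $\alpha=1/N_1$ and $\beta=1/N_2$ for odd integers $N_1,N_2$. By (D), both are at least $5$. If $N_1=N_2$ we are done, so suppose that $N_1>N_2$.

Then $q=n/N_2>1$. Choose a prime $\ell$ dividing $q$. It divides $n$, and hence does not divide $p$. Put $\tau=(\ell-1)/(2\ell)$. We claim that $\tau>\sigma=\alpha+\beta$. If $\ell\geq5$, then $\sigma\le\frac17+\frac15<\frac25\le\tau$. If $\ell=3$, then $3$ divides $N_1=n/p$, so $\sigma\le\frac19+\frac15<\frac13=\tau$.

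The $\ell$ residues $a=1+in/\ell$ all have $x_2=\beta$, and their values of $x_1$ are congruent to $\alpha+ip/\ell$ modulo $1$. At most one of them fails to be a unit. So there is a unit $a\neq1$ with $x_2=\beta$ and with $x_1$ equal to $\alpha+\tau$ or $\alpha+1-\tau$. For this unit $2\sigma<x_1+x_2<1$, and hence $x_3<1-2\sigma=\delta$. As also $x_2<2\beta$, this contradicts (A).
\end{proof}

\section{Even denominators}\label{S:even}

In this section we prove Theorem \ref{T:even}, and we assume its hypotheses throughout. Write $J=J(n)$ and
$$s=n\delta=2r-n.$$
The hypotheses give $\beta>1/8$ and $\delta<1/2$. The proof has three steps.

\begin{prop}\label{P:thin}
We have $p<8J^2$.
\end{prop}

\begin{prop}\label{P:two}
Either $s$ divides $r$, or $\gamma=\beta+1/2$.
\end{prop}

\begin{prop}\label{P:kill}
The integer $s$ does not divide $r$. If $\gamma=\beta+1/2$, then $p=1$.
\end{prop}

\begin{proof}[\eb{Proof of Theorem \ref{T:even} using Propositions \ref{P:two} and \ref{P:kill}.}]
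We get $p=1$ and $r=q+n/2$. Hence $n=4q+2$ and $r=3q+1$.
\end{proof}

We will use Kanold's theorem that any $J$ consecutive integers include one coprime to $n$ \cite{Ka}. It follows that if $\gcd(a_0,b,n)=1$, then any $J$ consecutive terms of the progression $a_0+ib$ include a unit modulo $n$. Indeed, only the primes that divide $n$ but not $b$ matter, and modulo their product we may divide by $b$.

\subsection{The triangle is thin.}

\begin{proof}[\eb{Proof of Proposition \ref{P:thin}.}]
The lattice $\bZ^2+\bZ(\alpha,\beta)$ has covolume $1/n$. Suppose that $\alpha\beta>J^2/n$. By Minkowski's Theorem, the lattice contains a nonzero vector $\xi\equiv b(\alpha,\beta)\pmod{\bZ^2}$ with $|\xi_1|<\alpha/J$ and $|\xi_2|<\beta/J$. Choose $1\le i\le J$ so that $a=1+ib$ is a unit. For this unit,
$$x_1=\alpha+i\xi_1<2\alpha\qquad\text{and}\qquad x_2=\beta+i\xi_2<2\beta.$$
Also $2a\neq2$, since $2i\xi\notin\bZ^2$. This contradicts (A). So $\alpha\beta\le J^2/n$, and the claim follows from $\beta>1/8$.
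\end{proof}

In particular $2\alpha<0.001$.

\subsection{Two families remain.} We prove Proposition \ref{P:two} separately for small and large $s$.

\begin{proof}[\eb{Proof of Proposition \ref{P:two} when $s<(1000J)^2$.}]
Suppose that a unit $a$ has $x_3<\delta$. We claim that it satisfies a second of the inequalities in (A). Assume $x_2\geq2\beta$, and put
$$Z=nx_3,\qquad E=n(1-x_2-x_3).$$
These are integers with $0<Z<s$ and $|E|<2p+s$. Modulo $n$ we have $E\equiv ap$ and $2Z\equiv as$, so $sE\equiv2pZ$. By Proposition \ref{P:thin} and the bounds on $s$ and $n$,
$$|sE-2pZ|<s(4p+s)<2(1000J)^4<n.$$
Hence $E=2pZ/s$ lies in $(0,2p)$. So $x_1=E/n<2\alpha$, as claimed.

By (A), $a$ is $1$ or $1+n/2$. Since $x_3<\delta<\gamma$, we must have $a=1+n/2$ with $r$ odd. As $a$ is a unit, $4\mid n$. But $\beta=\frac12-\alpha-\frac\delta2>\frac13$, contradicting (C).

Thus no unit has $nx_3<s$. Some unit has $nx_3=\gcd(r,n)$, and this number divides $s$. Therefore it equals $s$, and $s\mid r$.
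\end{proof}

\begin{proof}[\eb{Proof of Proposition \ref{P:two} when $s\geq(1000J)^2$.}]
By Proposition \ref{P:thin}, $2\alpha<\delta$. Consider the lattice $\Lambda=\bZ^2+\bZ(\beta,\gamma)$, of covolume $1/n$, in the plane with coordinates $(x_2,x_3)$. Label a point of $\Lambda$ by $a\in\bZ/n$ if it is congruent to $a(\beta,\gamma)$ modulo $\bZ^2$. By (A), the rectangle
$$R=(0,2\beta)\times(0,\delta)$$
contains at most one point whose label is a unit, since the only possible such label is $1+n/2$.

Put $\epsilon=(2\beta s)^{-1/2}<1/(500J)$. Minkowski's Theorem gives a primitive vector $\xi\in\Lambda$ with $|\xi_1|\le2\beta\epsilon$ and $|\xi_2|\le\delta\epsilon$. Write $\xi=(l,-k)/n$ with $k,l\in\bZ$, and put $d=\gcd(k,l)$. The functional
$$\lambda=kx_2+lx_3$$
maps $\Lambda$ onto $\bZ$ with kernel $\bZ\xi$, and it maps $\bZ^2$ onto $d\bZ$.

Let $b$ be the label of $\xi$. The group $\Lambda/(\bZ^2+\bZ\xi)$ is identified with $\bZ/d$ by $\lambda$, and with $\bZ/\gcd(b,n)$ by the labels. So the labels along the line $\lambda=j$ form a progression $a_0+ib$, and $\gcd(a_0,b,n)=1$ exactly when $j$ is coprime to $d$. Call such a line \emph{admissible}. The line through $(\beta,\gamma)$ is admissible, as this point has label $1$.

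An admissible line cannot have $2J$ consecutive lattice points in $R$, for two of them would have unit labels. Let $R'$ be the closed rectangle obtained by scaling $R$ by $0.99$ about its center $(\beta,\delta/2)$. Since $J\epsilon<1/500$, no admissible line meets $R'$.

\emph{Case 1: $l=0$.} Then the line through $(\beta,\gamma)$ passes through the center of $R$, which is impossible.

\emph{Case 2: $k=0$.} Then $d\gamma\in\bZ$, so $\delta$ is a positive multiple of $1/d$. The line $x_3=1/d$ is admissible. If $1/d<\delta$, it crosses $R$ and has more than $2J$ lattice points there. So $\delta=1/d$, and $r/s=d\gamma$ is an integer.

\emph{Case 3: $kl\neq0$.} Write $(k,l)=d(k_0,l_0)$, and change the sign of $\xi$ if necessary so that $k_0>0$. The interval $\lambda(R')$ has length
$$0.99\,d\,(2k_0\beta+|l_0|\delta)\geq0.99\,d\,(1-2\alpha)>2d/3,$$
and it contains no integer coprime to $d$.

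For $d\geq3$, consecutive integers coprime to $d$ differ by at most $2d/3$. (This is clear for $d=6$. Otherwise use $\pm1$ together with $(d\pm1)/2$, $d/2\pm1$ or $d/2\pm2$, according to $d$ modulo $4$.) Hence $d\le2$. The integers coprime to $d$ are then spaced $d$ apart, so $0.99\,(2k_0\beta+|l_0|\delta)<1$. Subtracting $2\beta+\delta=1-2\alpha$, we find
\begin{equation}\label{E:small}
2(k_0-1)\beta+(|l_0|-1)\delta<0.012.
\end{equation}
Since $2\beta>1/4$, we get $k_0=1$.

Now $\lambda(\beta,\gamma)\in\bZ$ and $d\le 2$ give $2\beta+2l_0\gamma\in\bZ$. Substituting $2\beta=1-2\alpha-\delta$ and $2\gamma=1+\delta$, we obtain
$$(l_0-1)\delta-2\alpha\in\bZ.$$
If $l_0>0$, this integer is zero by \eqref{E:small}, which is impossible because $0<2\alpha<\delta$. So $l_0<0$, and $(|l_0|+1)\delta+2\alpha$ is a positive integer less than $2\delta+0.013$. It must equal $1$. Then $\delta>0.49$, and \eqref{E:small} gives $l_0=-1$. Thus $2\delta+2\alpha=1$. This says that $\delta=2\beta$, that is, $\gamma=\beta+1/2$.
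\end{proof}

\subsection{Applying the new obstructions.}

\begin{proof}[\eb{Proof of Proposition \ref{P:kill}.}]
Suppose that $s\mid r$. Since $n$ is even, so are $s$ and $r$, and therefore $p$ is odd. The number $d=n/s=2r/s-1$ is an odd integer with $d\gamma\in\bZ$. As $\delta=1/d$ is less than $1/2$, we have $\delta\le1/3$.

Write $n=2^en_0$ with $n_0$ odd, so that $d\mid n_0$. Choose $i$ with $ip\equiv1\pmod{2^e}$, and let $a=2+in_0$. This is odd and congruent to $2$ modulo $n_0$, so it is a unit different from $2$. It has $x_3=\delta$ and $x_1=2\alpha+2^{-e}$. Then $x_1+x_3<1$, so $x_1+x_2+x_3=1$. This contradicts (B).

Now suppose that $\gamma=\beta+1/2$. Then $r=q+n/2$, $\delta=2\beta$ and $\beta=\frac14-\frac\alpha2>\frac16$. If $4\mid n$, then $q$ and $r$ have the same parity, so both are odd. This contradicts (C). Hence $n\equiv2\pmod4$ and $p$ is odd.

Assume that $p>1$. There is a unit $a\ne1$ with $x_1\le\alpha$. Indeed, if $p\nmid n$ we take a unit with $nx_1=\gcd(p,n)$. If $p\mid n$, then $\phi(n)>\phi(n/p)$, and we take a unit $a\neq1$ congruent to $1$ modulo $n/p$. As $1+n/2$ is even, $2a\neq2$.

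Because $a$ is odd, $x_2$ and $x_3$ differ by $1/2$. The smaller of them is then $\frac14-\frac{x_1}2$, which is less than $2\beta=\delta$. So two of the inequalities in (A) hold, a contradiction.
\end{proof}

\section{Two cylinders}\label{S:cyl}

In this section we prove Theorem \ref{T:last}. We use the part of the Veech dichotomy which says that parallel cylinders on a lattice surface have commensurable moduli \cite{V}.

Let $n=4q+2$ with $q\geq3$, and put $\theta=\pi/n$ and $\phi=q\theta=\frac\pi4-\frac\theta2$. The angles of the triangle are $\theta$, $\phi$ and $\phi+\frac\pi2$. Reflecting around the vertex of angle $\theta$ gives a star-shaped polygon centered at $0$. After scaling and rotating, its edges are
$$E^\pm_\psi=\{e^{i\psi}(t\pm i): t_0\le t\le t_1\},\qquad \psi\in2\theta\bZ,$$
where $t_0=\cot(\phi+\theta)$ and $t_1=\cot\phi$. The unfolding is obtained by gluing $E^+_\psi$ to $E^-_\psi$ by translation.

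The inner vertices of the star, where $t=t_0$, are zeros of $\omega$. They lie on the circle of radius $\rho=1/\sin(\phi+\theta)$, and their convex hull $\Pi$ is contained in the star. Complex conjugation preserves the star and exchanges $E^-_\psi$ with $E^+_{-\psi}$. Put
$$\lambda(\psi)=\frac{2\rho\sin\theta\,\sin(\phi-\psi)}{\cos\psi},$$
a decreasing function of $\psi$ for $|\psi|\le2\theta$.

\begin{lem}\label{L:cyl}
The unfolding has two vertical cylinders, of moduli $\lambda(0)/2$ and $\lambda(2\theta)/4$.
\end{lem}

\begin{proof}
Let $\psi\in\{0,\pm2\theta\}$. The edge $E^-_\psi$ runs from the inner vertex $I$ of argument $\psi-\phi-\theta$ to an outer vertex $O$. The next inner vertex $I'$ has argument $\psi-\phi+\theta$, which is at most $0$ because $q\geq3$. We have
$$\operatorname{Re}(I'-I)=\lambda(\psi)\cos\psi,\qquad \operatorname{Re}(O-I)=(t_1-t_0)\cos\psi.$$

Suppose that $0<t-t_0<\min(\lambda(\psi),t_1-t_0)$. The upward ray from $e^{i\psi}(t-i)$ crosses the triangle $IOI'$, enters $\Pi$, and reaches the real axis. By symmetry it continues inside the star to the point of $E^+_{-\psi}$ with the same parameter $t$. The length of this segment is $2(\cos\psi-t\sin\psi)$.

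Since $t_1-t_0=\rho\sin\theta/\sin\phi$, the inequality $\lambda(\psi)<t_1-t_0$ is equivalent to $\cos(2\phi-\psi)>0$. It therefore holds for $\psi=0$ and $\psi=2\theta$. For these two values, and for $0<t-t_0<\lambda(\psi)$, the segments starting on $E^-_\psi$ and on $E^-_{-\psi}$ both exist. They are glued into a closed trajectory. Its length is $4\cos\psi$ when $\psi=2\theta$, and $2$ when $\psi=0$, where the two segments coincide.

These trajectories fill a cylinder of height $\lambda(\psi)\cos\psi$. The cylinder is maximal, because its two boundary components contain the zeros $I$ and $I'$.
\end{proof}

\begin{proof}[\eb{Proof of Theorem \ref{T:last}.}]
Put $x=\sin\theta$. Using $\cot\phi=(1+\sin\theta)/\cos\theta$, we find that the ratio of the two moduli is
$$\frac{\lambda(2\theta)}{2\lambda(0)}=\frac{1-\cot\phi\,\tan2\theta}{2}=\frac{1-2x-4x^2}{2(1-2x^2)}.$$
If this were rational, then $x$ would have degree at most $2$ over $\bQ$. But $x=\cos\frac{q\pi}{2q+1}$ generates the maximal real subfield of the cyclotomic field of order $2q+1\geq7$, and so has degree at least $3$.
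\end{proof}

\section{Open problems}\label{S:open}

\begin{prob}
Decide the finitely many cases left by Theorem \ref{T:main}.
\end{prob}

We have not optimized the bound on $n$, and it is too large for a direct search. An argument for even $n$ in the style of Section \ref{S:odd}, using only a few explicit units, would avoid the need for one.

\begin{prob}
Find a closed formula for $\langle B^kf_a,f_b\rangle$ for all $k$.
\end{prob}

The residues in the proofs of (C) and (D) are much simpler than the computations that produce them, and we do not know why.

\begin{prob}
Classify, up to finitely many exceptions, the rational triangles whose unfoldings have orbit closure of rank one.
\end{prob}

Property (B) and Theorem \ref{T:last} use that the orbit is closed, so both would need replacements.

\end{document}
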